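\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\setlist{nolistsep}

\begin{document}

\title{Path Partitions in Regular Digraphs and Oriented Graphs\\ of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lo, Patel and Y{\i}ld{\i}z conjectured that every $d$-regular digraph on $n$ vertices can be covered by at most $n/(d+1)$ vertex-disjoint paths, and that $n/(2d+1)$ paths are enough in an oriented graph. They proved this when $d$ is linear in $n$. We prove both bounds for every $d$ above an absolute constant, with no restriction on $n$. We also show that, up to an error of $o(n/d)$, the number of paths needed is at most the largest number of disjoint vertex sets that are almost disconnected from the rest of the digraph.
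\end{abstract}

\section{Introduction}

A \emph{path cover} of a (di)graph $G$ is a set of vertex-disjoint (directed) paths which together contain every vertex. We write $\pi(G)$ for the least size of a path cover. The theorems of Dirac~\cite{Dirac} and Ghouila-Houri~\cite{GH} give $\pi(G)=1$ as soon as the minimum (semi-)degree reaches half the number of vertices. For smaller degrees there are two natural obstructions: $G$ may be disconnected, or it may resemble an unbalanced complete bipartite graph. Regularity rules out the second, and Magnant and Martin conjectured that the first is then the worst that can happen.

\begin{conjecture}[Magnant and Martin~\cite{MM}]\label{conj:MM}
Every $d$-regular graph $G$ on $n$ vertices has $\pi(G)\le n/(d+1)$.
\end{conjecture}

A digraph is \emph{$d$-regular} if all its in- and outdegrees equal $d$, and it is an \emph{oriented graph} if it has no cycle of length two. Lo, Patel and Y{\i}ld{\i}z proposed the following stronger statement. They proved it when $d\ge\alpha n$ and $n$ is large in terms of $\alpha$.

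\begin{conjecture}[Lo, Patel and Y{\i}ld{\i}z~\cite{LPY}]\label{conj:LPY}
Every $d$-regular digraph $G$ on $n$ vertices has $\pi(G)\le n/(d+1)$, and every $d$-regular oriented graph $G$ on $n$ vertices has $\pi(G)\le n/(2d+1)$.
\end{conjecture}

Both bounds are attained, by disjoint unions of complete digraphs and of regular tournaments respectively. We prove the conjecture for all sufficiently large degrees.

\begin{theorem}\label{thm:main}
There is a constant $d_0$ such that the following holds for all $d\ge d_0$ and all $n$. Every $d$-regular digraph $G$ on $n$ vertices has $\pi(G)\le n/(d+1)$. If $G$ is an oriented graph, then $\pi(G)\le n/(2d+1)$.
\end{theorem}

Since $d_0$ is absolute, the theorem includes digraphs of bounded degree and unbounded order. It does not settle the finitely many degrees below $d_0$, and our $d_0$ is very large. Applied to symmetric digraphs, it gives Conjecture~\ref{conj:MM} for $d\ge d_0$.

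The main ingredient also yields a structural result. It shows that $\pi(G)=o(n/d)$ unless $G$ has many small sets that are almost disconnected from the rest.

\begin{theorem}\label{thm:structure}
For every $\eps>0$ there is $d_1$ such that the following holds for $d\ge d_1$. Let $G$ be a $d$-regular digraph on $n$ vertices. Let $s$ be the largest number of disjoint vertex sets, each of which has at least $d/8$ vertices and is left by at most $\eps d^2$ edges. Then $\pi(G)\le s+\eps n/d$.
\end{theorem}

\subsection{Related work}

\subsubsection{Regular graphs}
Conjecture~\ref{conj:MM} was verified for $d\le5$ in~\cite{MM} and for $d=6$ by Feige and Fuchs~\cite{FF}. Gruslys and Letzter~\cite{GL} proved it for dense graphs, with cycles in place of paths. Montgomery, M\"uyesser, Pokrovskiy and Sudakov~\cite{MMPS} showed that $n/(d+1)$ paths can cover all but $o(n)$ vertices as $d\to\infty$; see also~\cite{LMS}. To cover every vertex, Feige, Ravi and Singh~\cite{FRS} used $O(n/\sqrt d)$ paths. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{C2} reduced this to $2n/(d+1)$ by means of P\'osa rotations.

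\subsubsection{Regular digraphs}
Outside the dense range of~\cite{LPY}, the best published bound that we know of is $\pi(G)=O(n\log d/d)$. It comes from the result of Christoph et al.~\cite{C1} that a uniformly random $1$-factor has $O(n\log d/d)$ cycles in expectation (see also Gajjala~\cite{Gaj}). Their proof exploits how close the upper and lower bounds for the permanent of a regular matrix are. We use the same idea in Section~\ref{sec:count}.

\subsubsection{Extending perfect matchings}
The contraction used in~\cite[Corollary~1.7]{LPY} gives the following consequence of Theorem~\ref{thm:main}.

\begin{corollary}
Let $d>d_0$. Every perfect matching of a $d$-regular bipartite graph on $n$ vertices is contained in a path cover with at most $n/2d$ paths.
\end{corollary}

\begin{proof}
Direct all edges from one class to the other, contract the matching and delete the loops. The result is a $(d-1)$-regular digraph on $n/2$ vertices, and its paths lift to alternating paths.
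\end{proof}

\subsection{Paths cannot be replaced by cycles}\label{sec:example}

In the dense range, \cite{LPY} gives a cover by at most $n/(d+1)$ disjoint \emph{cycles}. This fails in general for every $d\ge2$, as the following example shows.

Take one \emph{middle block}, which is a complete digraph on $d+1$ vertices minus a $2$-cycle. Take also $2d-2$ \emph{leaf blocks}. Each is a complete digraph on $d+2$ vertices minus a $2$-cycle and a $(d+1)$-cycle that share one vertex. Exactly $2d$ vertices now have in- and outdegree $d-1$. Add two new vertices, and join each by $2$-cycles to $d$ of these $2d$ vertices, one of them in the middle block, so that the digraph becomes $d$-regular.

It has $n=2d^2+3d-1$ vertices. The new vertices lie only on $2$-cycles, and each block needs a further cycle of its own. So at least $2d+1>n/(d+1)$ cycles are needed.

\section{Notation and preliminaries}

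Digraphs have no parallel edges, and have no loops unless we say so. We write $vu$ for the edge with \emph{tail} $v$ and \emph{head} $u$. Two vertices are \emph{adjacent} if some edge joins them, in either direction. We write $N^+(v)$ and $N^-(v)$ for the out- and inneighbourhood of $v$, and $\delta^0$ and $\Delta^0$ for the least and greatest value among all in- and outdegrees.

A \emph{cover} of $G$ is a spanning subdigraph with $\Delta^0\le1$, which we identify with its edge set. Its components are cycles and paths, and a path may be a single vertex. Its \emph{ends} are the vertices of outdegree $0$, and its \emph{starts} are those of indegree $0$. Clearly $\pi(G)$ is at most the number of components of any cover.

Given edge weights $x$, we write $x(E')$ for the total weight of a set $E'$ of edges, and $x(A,B)$ for the total weight of the edges from $A$ to $B$. Non-edges have weight $0$. We often give each vertex $v$ two copies, its \emph{row} $v^+$ and its \emph{column} $v^-$, and regard the edge $vu$ as joining $v^+$ to $u^-$.

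The notation $a\ll b$ means that $a$ is a positive constant that is small enough in terms of $b$. Logarithms are natural, and $\ee$ is their base.

\subsection{Sketch of proof of Theorem~\ref{thm:main}}

The core of the proof is Lemma~\ref{lem:key}. Given suitable edge weights, it produces a random cover with prescribed probabilities for its ends and starts. All but a small multiple of $n/d$ of its cycles contain a set that is almost disconnected from the rest.

We construct this cover in Section~\ref{sec:random}, by weighting each cover with the number of spanning arborescences of its residual digraph. The resulting distribution is reversible under flipping the cycles erased from a random walk. This implies that an edge has probability $O(t^2/d)$ even after conditioning on other edges, provided that their endpoints meet each neighbourhood in at most $t$ vertices. Hence few cycles are spread thinly over the digraph.

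A cycle that is not spread thinly tends to contain edges that can be switched with edges of other components, which merges the two. We perform such switches for as long as possible. The counting bounds of Section~\ref{sec:count} then show, in Section~\ref{sec:key}, that almost every remaining cycle contains an almost disconnected set.

This gives the required bound with room to spare, unless almost all vertices lie in near-complete digraphs or near-regular tournaments. We call these clusters and study them in Section~\ref{sec:clusters}. In Section~\ref{sec:main} we remove the clusters that are very weakly attached, so that they contribute almost nothing to the error term. We then use a multiflow to arrange that each path is likely to pick up a cluster at both of its endpoints. The saving obtained in this way pays for all errors.

\section{Clusters}\label{sec:clusters}

In this section and in Section~\ref{sec:proofmain}, we fix constants
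\[
1/d\ll\eps\ll\eta\ll\theta\ll\gamma\ll\nu\ll\tau\ll1,
\]
with $\theta$ rational, and a $d$-regular digraph $G$ with vertex set $V$. Let $q=2$ if $G$ is oriented, and $q=1$ otherwise.

We first choose weights $x^0$ that avoid most $2$-cycles. Start with weight $1/d$ on every edge. Decompose the undirected graph formed by the $2$-cycles of $G$ into cycles and a forest. Along each of these cycles, put weight $2/d$ on the edges in one direction and $0$ on the opposite edges. Then all row and column sums of $x^0$ are $1$, and any two adjacent vertices are joined by an edge of weight at least $1/d$. The $2$-cycles with two positive weights form a forest. Moreover,
\begin{equation}\label{eq:x0}
\text{exactly } d\cdot x^0(S,V\setminus S)\text{ edges of $G$ leave $S$, for every }S\subseteq V.
\end{equation}

A \emph{cluster} is a non-empty set $X$ with $|X|\le(q+\gamma)d$ and $\delta^0(G[X])\ge(1-\eta)d$. Thus $|X|\ge q(1-\eta)d$, and each vertex of $X$ is adjacent to all but at most $2\gamma d$ vertices of $X$. Fix a maximal family $\cX$ of disjoint clusters, and let $U$ be the set of vertices outside them.

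An $m$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander} if, for every set $S$ with $\tau m\le|S|\le(1-\tau)m$, at least $|S|+\nu m$ vertices have at least $\nu m$ inneighbours in $S$.

\begin{theorem}[{\cite{KOT} and \cite[Lemma~13.1]{KO}}]\label{thm:robust}
Let $1/m\ll\nu\ll\tau\ll1$. Every $m$-vertex robust $(\nu,\tau)$-outexpander with $\delta^0\ge m/12$ has a Hamilton cycle. Every $m$-vertex oriented graph with $\delta^0\ge0.4m$ is a robust $(\nu,\tau)$-outexpander.
\end{theorem}

\begin{lemma}\label{lem:cluster}
Let $X$ be a cluster.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $A,B\subseteq X$ and $x^0(A,X\setminus B)+x^0(X\setminus A,B)<1/4$, then $A=B\in\{\emptyset,X\}$.
\item Add at most $\gamma d$ new vertices to $G[X]$, each with at least $d/5$ inneighbours and at least $d/5$ outneighbours in $X$. The resulting digraph has a Hamilton cycle.
\end{enumerate}
\end{lemma}

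\begin{proof}
(i) Every row and column of $X$ has weight at least $1-2\eta$ inside $X$, and so has weight at least $1/2$ on its own side of the cut. If the conclusion fails, then $A$, $B$, $X\setminus A$ and $X\setminus B$ therefore all have size at least $d/4$.

Consider an adjacent pair that lies inside $A\setminus B$, inside $B\setminus A$, or between $A\cap B$ and $X\setminus(A\cup B)$. It contributes at least $1/d$ to the cut, so there are fewer than $d/4$ such pairs. Hence $|A\setminus B|,|B\setminus A|\le3\gamma d$. But then $A\cap B$ and $X\setminus(A\cup B)$ have size at least $d/5$, and there are more than $d/4$ adjacent pairs between them, a contradiction.

(ii) The digraph $G[X]$ is a robust $(\nu,\tau)$-outexpander. This is immediate if $q=1$, and follows from Theorem~\ref{thm:robust} if $q=2$. As $\gamma\ll\nu$, the new digraph is a robust $(\nu/2,2\tau)$-outexpander, and Theorem~\ref{thm:robust} applies to it.
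\end{proof}

\begin{lemma}\label{lem:closed}
Suppose that $|S|\ge d/8$ and that at most $2\eps d^2$ edges leave $S$. Then $|X\setminus S|\le d/4$ for some $X\in\cX$, or $|S\cap U|>(q+\gamma)d$.
\end{lemma}

\begin{proof}
Suppose not. Let $S_0$ consist of the vertices of $S$ that have at least $\eta d/2$ inneighbours or at least $\eta d/2$ outneighbours outside $S$. As many edges enter $S$ as leave it, so $|S_0|\le8\eps d/\eta\le\eta d/2$. A vertex of $S\cap X$ with $X\in\cX$ is adjacent to at least $d/5$ vertices of $X\setminus S$, and so lies in $S_0$. Hence $S\setminus S_0$ is a cluster inside $U$, contrary to the maximality of $\cX$.
\end{proof}

\section{Covers with few cycles}\label{sec:main}

We now state the main lemma and deduce our theorems from it. Its proof occupies Sections~\ref{sec:random}--\ref{sec:key}.

\begin{lemma}\label{lem:key}
Let $1/d\ll\eps\ll1$. Let $G$ be a digraph on an $n$-vertex set $V$, with loops allowed and with $\Delta^0(G)\le d$. Let $x\colon E(G)\to[1/(4d),4/d]$ be such that, for all $v\in V$,
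\[
a_v:=1-x(v,V)\ge\eps/d\qquad\text{and}\qquad b_v:=1-x(V,v)\ge\eps/d .
\]
Put $\kappa=n/d+\sum_va_v$. Call $S\subseteq V$ \emph{closed} if $|S|\ge d/8$ and $x(S,S)\ge|S|-\eps d$. Then $G$ has a random cover $F^*$ with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item Each vertex $v$ is an end with probability $a_v$. Distinct vertices $v,v'$ are both ends with probability at most $2a_va_{v'}$. The same holds for starts, with $b$ in place of $a$.
\item Each $2$-cycle of $G$ lies in $F^*$ with probability at most $d^{-3/2}$.
\item The expected number of cycles of $F^*$ that have length at least $3$ and contain no closed set is at most $2\eps\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Choose $\eps'\ll\eps$, and apply Lemma~\ref{lem:key} with $\eps'$ to the support of $x=(1-\eps'/d)x^0$. Here $\kappa\le2n/d$. In expectation, the cover has $\eps'n/d$ paths, at most $nd^{-3/2}$ cycles of length two, and at most $4\eps'n/d$ other cycles without a closed set. By~\eqref{eq:x0}, at most $s$ cycles contain a closed set.
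\end{proof}

For Theorem~\ref{thm:main} we also need the fractional form of the Lov\'asz--Cherkassky theorem.

\begin{theorem}[\cite{Lov,Cher}]\label{thm:LC}
Consider an undirected network with rational capacities and a set of terminals. For each terminal $z$, let $\lambda_z$ be the least capacity of a cut that separates $z$ from the other terminals. Then there are weighted paths between distinct terminals which together respect the capacities, and such that the paths ending at $z$ have total weight $\lambda_z$ for every $z$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

We use the setting of Section~\ref{sec:clusters}. Put $D=qd+1$ and $k=|\cX|$. We must show that $\pi(G)\le n/D$. Implicit constants in this proof are absolute.

\step{Step 1: Isolating the clusters.}
Form an undirected network on the rows, the columns and a terminal $z_X$ for each $X\in\cX$. Join $v^+$ to $u^-$ with capacity $x^0_{vu}$, and join $z_X$ to each column of $X$ with capacity $\theta/|X|$.

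Let $\lambda_X\le\theta$ be the least capacity of a cut that separates $z_X$ from the other terminals. Let $S_X\ni z_X$ be an inclusion-minimal side of such a cut. The cut function $c$ satisfies $c(S\setminus S')+c(S'\setminus S)\le c(S)+c(S')$, so the sets $S_X$ are disjoint. Let $A_X$ and $B_X$ be the sets of vertices whose rows, respectively columns, lie in $S_X$.

If $\lambda_X<\theta$, then by Lemma~\ref{lem:cluster}(i) the cut does not split the rows and columns of any cluster. Hence $X\subseteq A_X\cap B_X$, and $A_X\cup B_X$ meets no other member of $\cX$. Call $X$ \emph{sealed} if $\lambda_X<\theta$ and $|A_X\setminus X|+|B_X\setminus X|\le\gamma d$. In this case put $j_X=|B_X\setminus A_X|$.

\begin{claim}\label{clm:sealed}
Let $X$ be sealed. Then $|A_X|=|B_X|$ and $|A_X\cup B_X|\ge D+j_X/2$. Each vertex of $B_X\setminus X$ has at least $d/5$ inneighbours in $X$, and each vertex of $A_X\setminus X$ has at least $d/5$ outneighbours in $X$.
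\end{claim}

\begin{proof}
Counting weights gives $\bigl||A_X|-|B_X|\bigr|\le\lambda_X<1$. Since the cut is minimum, each $u\in B_X\setminus X$ has $x^0(A_X,u)\ge1/2$, and hence $x^0(X,u)\ge1/2-2\gamma$. This gives the bound on inneighbours, and the bound on outneighbours is symmetric.

Let $X'=A_X\cap B_X$ and $c=D-|X'|$. The set $X'$ spans at most $|X'|(|X'|-1)/q$ edges, so at least $c|X'|/q$ edges leave it. By~\eqref{eq:x0}, at most $d(j_X+\theta)$ edges leave it. Hence $c\le(j_X+\theta)/(1-\eta)$. As $c$ is an integer, $c\le3j_X/2$. Finally, $|A_X\cup B_X|=D-c+2j_X$.
\end{proof}

Let $R=V\setminus\bigcup A_X$ and $C=V\setminus\bigcup B_X$, where the unions are over the sealed clusters. Call the rows of $R$ and the columns of $C$ \emph{remaining}. Put $U_0=U\cap R\cap C$ and $j=\sum j_X$. Then $|R|=|C|$, and at most $2(|U_0|+j)$ remaining rows and columns belong to vertices of $U$.

For sealed $X$, let $\mu_X$ be the capacity of the edges from $S_X$ to remaining rows and columns. For unsealed $X$, let $\mu_X=\lambda_X$. Put $\mu=\sum_X\mu_X$. An unsealed cluster either has $\mu_X=\theta$, or has more than $\gamma d$ remaining rows and columns of $U$ in its set $S_X$. So the number $k'$ of unsealed clusters satisfies
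\begin{equation}\label{eq:kprime}
k'\le\frac{\mu}{\theta}+\frac{2(|U_0|+j)}{\gamma d}.
\end{equation}

\step{Step 2: Shifting the weights.}
Apply Theorem~\ref{thm:LC}. The paths that end at $z_X$ saturate the cut around $S_X$. So each of them crosses it exactly once, and no other path crosses it.

Give the clusters independent uniformly random signs. Keep the paths that join terminals of opposite signs, and direct them from positive to negative. For a kept path of weight $w$, add $w/4$ to $x^0$ on each edge that it traverses from row to column, and subtract $w/4$ on each edge that it traverses from column to row.

This changes no row sum. It lowers some column sums in positive clusters, and raises some column sums in negative clusters $X$, each by at most $\theta/|X|$. For each column $u$ whose sum was raised, scale down the weights of the edges from $X$ to $u$ until the sum is $1$ again. The resulting weights $x^1$ satisfy $x^0/2\le x^1\le5x^0/4$, and all their row and column sums are at most $1$.

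For $v\in R$ and $X\in\cX$, define
\[
a_{v,X}=\begin{cases}x^1(v,B_X)&\text{if $X$ is sealed,}\\ 1-x^1(v,V)&\text{if $X$ is unsealed and $v\in X$,}\\ 0&\text{otherwise.}\end{cases}
\]
Then $\sum_Xa_{v,X}=1-x^1(v,C)$. Define $b_{u,X}$ for $u\in C$ symmetrically, using $x^1(A_X,u)$ and $1-x^1(V,u)$. Put $i_X=\sum_va_{v,X}$ and $o_X=\sum_ub_{u,X}$. Since $|R|=|C|$, we have $\sum_X i_X=\sum_X o_X$. Also $i_X+o_X\le2\mu_X\le2\theta$.

We can write $o_X-i_X=c_X\pm g_X$, where $c_X$ does not depend on the signs and $\pm$ is the sign of $X$. Here $4g_X$ is the weight of the kept paths that end at $z_X$ and, if $X$ is sealed, leave $S_X$ directly to a remaining row or column. We have $\EE g_X=\mu_X/8$, and $g_X$ is unchanged when all signs are reversed. Hence $\EE|o_X-i_X|\ge\mu_X/8$. Fix signs with $\sum_X|o_X-i_X|\ge\mu/8$. Then
\begin{equation}\label{eq:gain}
\sum_X\max\{i_X,o_X\}\ge\sum_Xi_X+\mu/16 .
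\end{equation}

\step{Step 3: Choosing a cover.}
Take the edges from $R$ to $C$ on which $x^1$ is positive, and give them the weights $x=(1-\eps/d)x^1$. Identify $R\setminus C$ with $C\setminus R$ by any bijection. This gives a digraph on $|R|$ vertices to which Lemma~\ref{lem:key} applies, with
\[
\sum_Xa_{v,X}\le a_v\le\sum_Xa_{v,X}+\eps/d,
\]
and similarly for $b_u$. Let $F^*$ be the random cover that it provides. (If $R=\emptyset$, take $F^*$ to be empty.)

Independently give each end $v$ of $F^*$ at most one label, choosing the label $X$ with probability $a_{v,X}/a_v$. Label the starts in the same way. Say that $X$ is \emph{hit} if some end or start has label $X$. By Lemma~\ref{lem:key}(i) and inclusion--exclusion, $X$ is hit with probability at least $\max\{i_X-i_X^2,\,o_X-o_X^2\}$ and at most $2\theta$. The expected number of paths of $F^*$ is $\sum_va_v$. So~\eqref{eq:gain} gives
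\begin{equation}\label{eq:hit}
\EE[\text{number of paths of }F^*]+\EE[\text{number of clusters not hit}]\le k-\mu/20+\eps|R|/d .
\end{equation}

\step{Step 4: Reinserting the sealed clusters.}
Undo the identification. The edges of $F^*$ now form a cover of $G$ minus the sealed clusters. Its ends are those of $F^*$ together with the vertices of the sets $A_X\setminus X$. Its starts are those of $F^*$ together with the vertices of the sets $B_X\setminus X$.

We insert the sealed clusters one at a time, in a uniformly random order, by the method of~\cite[Lemma~4.3]{LPY}. At the turn of $X$, choose a bijection $\phi\colon B_X\setminus X\to A_X\setminus X$ such that $\phi(u)=v$ whenever a current path runs from $u\in B_X\setminus X$ to $v\in A_X\setminus X$. For each $u\in B_X\setminus X$, add a vertex to $G[X]$ that has the inneighbours of $u$ and the outneighbours of $\phi(u)$ in $X$.

By Claim~\ref{clm:sealed} and Lemma~\ref{lem:cluster}(ii), this digraph has a Hamilton cycle. Add the corresponding edges of $G$ to the cover. If every $u$ was joined to $\phi(u)$ by a current path, this creates a single cycle, which contains $A_X\cup B_X$. In this case we say that $X$ \emph{closes}. Otherwise no cycle is created. At the end we have a cover of $G$ with the same ends and starts as $F^*$.

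Call a sealed cluster $X$ \emph{shared} if $A_X\cup B_X$ meets $A_{X'}\cup B_{X'}$ for another sealed cluster $X'$. Let $k_s$ be the number of shared clusters. A common vertex lies in $A_X\cap B_{X'}$ or in $B_X\cap A_{X'}$, and it forms a path by itself until $X$ or $X'$ is inserted. Thus $X$ does not close if it comes before $X'$. So, for shared $X$,
\begin{equation}\label{eq:shared}
\PP(X\text{ closes and is not hit})\le\tfrac12\PP(X\text{ is not hit})\le\PP(X\text{ is not hit})-\tfrac14 .
\end{equation}

\step{Step 5: Counting components.}
Every cycle of our cover either was created by a cluster that closed, or is a cycle of $F^*$ inside $R\cap C$. By Lemma~\ref{lem:key}(ii) and~(iii) and the choice of $x^0$, the expected number of cycles of the second kind that contain no closed set is at most $3\eps\kappa$.

A closed set $S\subseteq R\cap C$ has $x^1(S,V\setminus S)\le\eps d$. By~\eqref{eq:x0}, it is left by at most $2\eps d^2$ edges. So, by Lemma~\ref{lem:closed}, a cycle containing $S$ either has more than $(q+\gamma)d$ vertices in $U_0$, or contains all but at most $d/4$ vertices of some unsealed cluster $X$. In the latter case we \emph{assign} the cycle to one such $X$. We also assign each cycle created in Step~4 to the cluster that closed it. Each cluster is assigned at most one cycle.

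Suppose that $X$ is hit and has a cycle assigned to it. An end with label $X$ has an outneighbour on this cycle, and a start with label $X$ has an inneighbour on it. So we may open the cycle and attach it to the path in question. Different clusters use different ends and starts, so we can do this for all of them.

Now take expectations and use~\eqref{eq:hit} and~\eqref{eq:shared}. Since $\kappa\le2|R|/d+2\mu$ and $|R|\le|U_0|+j+3dk'$, we obtain
\[
\pi(G)\le k-\frac{\mu}{20}-\frac{k_s}{4}+\frac{|U_0|}{(q+\gamma)d}+O(\eps)\Bigl(\mu+k'+\frac{|U_0|+j}{d}\Bigr).
\]
To bound $n$ from below, count $U_0$, the sets $A_X\cup B_X$ of the sealed clusters that are not shared, and all other clusters. These sets are disjoint. Every cluster has at least $(1-2\eta)D$ vertices, and $j_X\le\gamma d$ for sealed $X$. So Claim~\ref{clm:sealed} gives
\[
\frac nD\ge k+\frac{|U_0|}{D}+\frac{j}{2D}-2\eta k'-2\gamma k_s .
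\]
Subtracting and using~\eqref{eq:kprime}, we find that
\[
\frac nD-\pi(G)\ge\Bigl(\frac1{20}-O\Bigl(\frac\eta\theta\Bigr)\Bigr)\mu+\frac{k_s}{5}+\Bigl(\frac{\gamma}{10}-O\Bigl(\frac\eta\gamma\Bigr)\Bigr)\frac{|U_0|+j}{d}\ge0 .
\]
This proves Theorem~\ref{thm:main}. \qed

\section{A random cover}\label{sec:random}

From now on, $G$, $x$, $a_v$, $b_v$ and $\kappa$ are as in Lemma~\ref{lem:key}, and $1/d\ll\zeta\ll\eps$. Implicit constants may depend on $\eps$ and $\zeta$. The notation $o(\cdot)$ refers to $d\to\infty$, uniformly in $G$ and $x$.

Note that $\sum_v a_v=\sum_v b_v$. Also $\kappa\ge1/4$, because $a_v\ge1-4n/d$. The \emph{weight} of a cover $F$ is
\[
x^F=\prod_{e\in F}x_e\prod_{v\text{ an end}}a_v\prod_{v\text{ a start}}b_v .
\]
If $H$ is a non-negative $n\times n$ matrix with entries at most $4/d$ and row sums at most $1-\eps/d$, then
\begin{equation}\label{eq:trace}
\sum_{i\ge1}\frac{\operatorname{tr}H^i}{i}\le\frac{4n}d\sum_{i\ge1}\frac{(1-\eps/d)^{i-1}}{i}=O(\kappa\log d).
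\end{equation}

Let $R$ be a strongly connected weighted digraph in which each vertex has equal in- and outweight. Its Laplacian $L$ is the diagonal matrix of outweights minus the weighted adjacency matrix. Write $L(W)$ for $L$ with the rows and columns indexed by $W$ deleted. By the matrix-tree theorem, $\tau=\det L(\{v\})$ is positive and does not depend on $v$. For a directed cycle $\Gamma$ in $R$, put
\[
\omega(\Gamma)=\frac{\det L(V(\Gamma))}{\tau}\prod_{f\in\Gamma}\operatorname{weight}(f).
\]
We use the cycle decomposition of a finite Markov chain, in the following form.

\begin{theorem}[{\cite{QQ}; see \cite[Chapter~1]{JQQ}}]\label{thm:Qian}
Run the random walk on $R$, and erase each cycle as soon as it is formed. Almost surely, the number of times that $\Gamma$ is erased in the first $s$ steps is $(\omega(\Gamma)+o(1))s/m$ as $s\to\infty$, where $m$ is the total weight of $R$. In particular, the values $\omega(\Gamma)$ of the cycles through an arc sum to the weight of that arc.
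\end{theorem}

Add a \emph{root} $r$ to the rows and columns of $G$. The \emph{links} are the arcs $v^+u^-$ of weight $x_{vu}$ for $vu\in E(G)$, the arcs $v^+r$ of weight $a_v$, and the arcs $ru^-$ of weight $b_u$. A cover $F$ corresponds to a set of links that meets each row and each column exactly once, and $x^F$ is the product of their weights.

The \emph{residual digraph} $R_F$ consists of all links together with the reverse of each link of $F$, where the reversed links have weight $1$. Every row and column has in- and outweight $1$, so the root is balanced as well. Being balanced and connected, $R_F$ is strongly connected. Let $L_F$, $\tau_F$ and $\omega_F$ be as above. (Random walks on such digraphs were used by Goel, Kapralov and Khanna~\cite{GKK} to find perfect matchings.)

Let $\mathbf F$ be the random cover with
\[
\PP(\mathbf F=F)\ \text{ proportional to }\ x^F\tau_F .
\]
To \emph{flip} a cycle $\Gamma$ of $R_F$, remove from $F$ the links that $\Gamma$ traverses backwards and add those that it traverses forwards. This gives a cover $F'$, and the reverse $\Gamma'$ of $\Gamma$ is a cycle of $R_{F'}$. A link of $F$ is traversed forwards only by the $2$-cycle that it forms with its reverse, and in that case $F'=F$.

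The matrices $L_F(V(\Gamma))$ and $L_{F'}(V(\Gamma))$ are equal. Moreover, $x^F$ times the product of the weights on $\Gamma$ equals $x^{F'}$ times the product of the weights on $\Gamma'$. Hence
\begin{equation}\label{eq:balance}
\PP(\mathbf F=F)\,\omega_F(\Gamma)=\PP(\mathbf F=F')\,\omega_{F'}(\Gamma').
\end{equation}

For a subdigraph $Q$ of $G$, let $t(Q)$ be the largest number of vertices of $Q$ in one in- or outneighbourhood of $G$.

\begin{lemma}\label{lem:measure}
The random cover $\mathbf F$ has the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item Each link lies in $\mathbf F$ with probability equal to its weight, and $\mathbf F$ satisfies Lemma~\ref{lem:key}{\rm(i)}.
\item If $Q\subseteq E(G)$, $e\in E(G)\setminus Q$ and $t\ge\max\{1,t(Q)\}$, then
\[
\PP(Q\cup\{e\}\subseteq\mathbf F)\le\frac{100t^2}{\eps^2d}\,\PP(Q\subseteq\mathbf F).
\]
\item $\PP(\mathbf F=F)\le x^F\exp(n+O(\kappa\log d))$ for every cover $F$.
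\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider a link of weight $p$. By Theorem~\ref{thm:Qian}, the flips that add it have total $\omega$-value $p$ when it is absent. The flips that remove it have total value $1-p$ when it is present. By~\eqref{eq:balance}, it is present with probability $p$.

A cycle passes through $r$ at most once, so a flip creates at most one end and destroys at most one end. Balancing the flips into and out of the event that $v$ and $v'$ are both ends gives
\[
(2-a_v-a_{v'})\,\PP(v\text{ and }v'\text{ are ends})\le2a_va_{v'} .
\]
This suffices if $a_v+a_{v'}\le1$. Otherwise the probability is at most $\min\{a_v,a_{v'}\}\le2a_va_{v'}$. The argument for starts is the same.

(ii) Let $e=vu$ and $F\supseteq Q\cup\{e\}$. Let $W$ be the set of rows and columns met by the links of $Q$. The random walk on $R_F$ can enter $W$ only by moving from a row to a column. From a row outside $W$, it moves to $r$ with probability at least $\eps/d$, and to $W$ with probability at most $4t/d$. So, starting from $v^+$, it reaches $r$ before $W$ with probability at least $\eps/(5t)$. The same holds for the time-reversed walk, with the roles of rows and columns exchanged.

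Start the walk at $r$ and split it into excursions from $r$. By the Markov property, in the long run at least a fraction $(\eps/5t)^2$ of the visits to $v^+$ belong to excursions that avoid $W$. Each such visit accounts for one erased cycle that passes through $v^+$ and avoids $W$. By Theorem~\ref{thm:Qian}, the cycles $\Gamma$ of this kind have total value at least $(\eps/5t)^2$.

Flipping such a cycle gives a cover $F'\supseteq Q$, and $\Gamma'$ uses the link $v^+u^-$. For fixed $F'$, the cycles through this link have total value $x_e\le4/d$. Summing~\eqref{eq:balance} over all these pairs $(F,\Gamma)$ proves~(ii).

(iii) We have $\tau_F=\det L_F(\{r\})=\det(I-H)$. Here $H_{vv'}=x_{vu}$ if $v'u\in F$, and $H_{vv'}=0$ if $v'$ is an end. By~\eqref{eq:trace}, $\exp(-O(\kappa\log d))\le\tau_F\le1$.

It remains to bound $\sum_Fx^F$ from below. Let $m=\lceil\sum_v a_v\rceil$. Extend $x$ to a doubly stochastic matrix by adding $m$ columns with entries $a_v/m$ and $m$ rows with entries $b_u/m$, where all entries of the new $m\times m$ corner are equal. These corner entries are at most $1/m$. So the permutations that extend a given cover $F$ contribute at most $x^F$ to the permanent. The van der Waerden bound~\cite{Ego,Fal} says that a doubly stochastic matrix of order $N$ has permanent at least $N!/N^N\ge\ee^{-N}$. Hence $\sum_Fx^F\ge\ee^{-n-m}$.
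\end{proof}

\begin{corollary}\label{cor:thin}
For $t\ge1$, the expected number of vertices on cycles $K$ of $\mathbf F$ with $t(K)\le t$ is $O(t^3\kappa)$.
\end{corollary}

\begin{proof}
Suppose that $v$ lies on such a cycle, and delete the edge leaving $v$. This gives a path $Q$ from $N^+(v)$ to $v$ with $t(Q)\le t$. Any cover contains at most $t$ such paths, because the longest of them contains the first vertices of all of them. By Lemma~\ref{lem:measure}(ii), $v$ lies on such a cycle with probability $O(t^3/d)$.
\end{proof}

\section{Counting covers}\label{sec:count}

Suppose that equally large sets of ends and starts are prescribed. We try to build a cover with these ends and starts one edge at a time. At each step we \emph{name} a vertex $u$ that is not a start and has not been named before. We may use any rule that depends on the past. We then either add an edge $vu$ or fail. Its tail $v$ must be \emph{available}, meaning that it is not an end and has no outedge yet. We call $v$ \emph{fresh} if its edges to the previously named vertices have total weight at most $1/2$.

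The next lemma is a variant of the bound of Huber and Law~\cite{HL} for the permanent. For $0\le y\le x$, define $y^F$ like $x^F$, with $y$ on the edges and with the same $a_v$ and $b_v$.

\begin{lemma}\label{lem:huber}
There is $\delta=O(\log d/d)$ such that the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item $\sum_Fy^F\le\ee^{\kappa-n}\prod_v\bigl(y(v,V)+3a_v+\delta\bigr)$ whenever $0\le y\le x$.
\item There is a random version of the above process that adds $vu$ with probability $\ee\,\alpha_v\exp(-\sum_{v'}\alpha_{v'})$, where the sum is over the available vertices. Here $\alpha_v\ge x_{vu}/2$, and $\alpha_v\le3x_{vu}$ if $v$ is fresh.

Moreover, fix a naming rule for each choice of ends and starts. Let $\psi\ge0$ be a function on covers whose expected value on the output of each of these processes is at most $1$, where failure counts as $0$. Then
\begin{equation}\label{eq:admissible}
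\sum_Fx^F\psi(F)\le\exp(-n+O(\kappa\log d)).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d'=d/4$ and $h(s)=s+3+\log(s+2)$. For $s\ge0$ and $0\le a\le1$, we have $h(s+a)-h(s)\ge a+a/(s+3)\ge a+a^2/h(s)$. Hence
\begin{equation}\label{eq:h}
h(s+a)\ge h(s)\exp(a/h(s)).
\end{equation}
Choose numbers $c_v$ with $y(v,V)\le c_v\le1$. When the set of named vertices is $W$, let $s_v=d'(c_v-y(v,W))$. Let $\Pi$ be the product of $h(s_v)/(\ee d')$ over the available vertices.

When $u$ is named, put $\alpha_v=d'y_{vu}/h(s_v-d'y_{vu})$ and $p_v=\ee\,\alpha_v\exp(-\sum_{v'}\alpha_{v'})$. Then $\sum_v p_v\le1$, so we may add $vu$ with probability $p_v$ and fail otherwise. By~\eqref{eq:h}, adding $vu$ changes $\Pi$ to a value $\Pi'$ with $y_{vu}\Pi'\le p_v\Pi$.

The final value of $\Pi$ is $1$. So $\prod_{e\in F}y_e$ is at most the initial value of $\Pi$ times the probability that the process outputs $F$. If there are $i$ ends, the initial value is at most $\ee^{i-n}\prod_{v\text{ not an end}}(c_v+\delta)$, where $\delta=(3+\log(d'+2))/d'$.

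Multiply by the weights of the ends and starts, and sum over all choices of them. For any $\psi$ as in~(ii), we obtain
\[
\sum_Fy^F\psi(F)\le\ee^{-n}\prod_v(1+b_v)\prod_v(c_v+\ee a_v+\delta).
\]
Taking $c_v=y(v,V)$ and $\psi=1$ gives~(i). Taking $y=x$ and $c_v=1$ gives~(ii).
\end{proof}

\begin{lemma}\label{lem:cycles}
With probability at least $1-d^{-3}$, the cover $\mathbf F$ has at most $\kappa\log^2d$ cycles.
\end{lemma}

\begin{proof}
Write $c(F)$ for the number of cycles of $F$, and put $\beta_v=3a_v+\delta$. For a $2$-colouring $\chi$ of $V$, let $y_\chi$ be the restriction of $x$ to the monochromatic edges. By Lemma~\ref{lem:huber}(i),
\[
\sum_F2^{c(F)}x^F\le\sum_\chi\sum_Fy_\chi^F\le\ee^{\kappa-n}\sum_\chi\prod_v\bigl(y_\chi(v,V)+\beta_v\bigr).
\]
Expand the product, so that each vertex $v$ chooses either an outedge or the term $\beta_v$. If $i$ vertices choose $\beta_v$ and the chosen edges form $c$ cycles, then $2^{i+c}$ colourings are compatible with the choice.

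Interpret $2^c$ as the number of sets of these cycles, and choose that set first. This bounds the last sum by
\[
\prod_v(1+2\beta_v)\prod_K\Bigl(1+\prod_{e\in K}x_e\Bigr),
\]
where $K$ runs over the cycles of $G$. By~\eqref{eq:trace}, this is $\exp(O(\kappa\log d))$. Lemma~\ref{lem:measure}(iii) now gives $\EE\,2^{c(\mathbf F)}\le\exp(O(\kappa\log d))$, and Markov's inequality completes the proof.
\end{proof}

Edges $vu$ and $v'u'$ are \emph{partners} if $v\ne v'$, $u\ne u'$, and both $vu'$ and $v'u$ are edges of $G$. Let $\Phi(e)$ be the set of partners of $e$, and put $\Phi(J)=\bigcup_{e\in J}\Phi(e)$. A cover contains at most $d$ partners of any edge.

\begin{lemma}\label{lem:walks}
Let $\rho\ge1/d$, and suppose that each edge of $Y\subseteq E(G)$ has at most $\rho d^2$ partners in $Y$. From any given vertex to any given vertex, there are $O(\rho^{1/4}d^2)$ walks of length three whose middle edge is in $Y$, and $O(\rho^{3/4}d^5)$ walks of length six inside $Y$.
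\end{lemma}

\begin{proof}
Let $M$ be $1/d$ times the adjacency matrix of $Y$. Let $c(v,v')$ be the number of common outneighbours of $v$ and $v'$ in $Y$. For every $v$, we have $\sum_{v'}c(v,v')^2\le\rho d^3+2d^2\le3\rho d^3$. So, for a non-negative row vector $f$ with $\|f\|_1\le1$, the Cauchy--Schwarz inequality gives
\[
\|fM\|_2^2=\frac1{d^2}\sum_{v,v'}f_vf_{v'}c(v,v')\le\frac1{d^2}\Bigl(\sum_{v,v'}f_vf_{v'}c(v,v')^2\Bigr)^{1/2}\le\|f\|_2\sqrt{3\rho/d}.
\]
Start with $f$ equal to $1/d$ on a subset of a neighbourhood and $0$ elsewhere. Then $d\|f\|_2^2\le1$, so $d\|fM\|_2^2=O(\rho^{1/2})$ and $d\|fM^2\|_2^2=O(\rho^{3/4})$. The same bounds hold for the transpose of $M$. Split the walks after two edges and after three edges respectively, and apply the Cauchy--Schwarz inequality once more.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Put $\ell_0=d^{0.001}$ and $\Lambda=\kappa\log^4d$. A cycle is \emph{short} if its length is at most $\ell_0$. A cover has at most $n\le\kappa d$ cycles. So, in proving~(iii), we may ignore events of probability $O(d^{-3})$.

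\step{Step 1: Defining $F^*$.}
Start with $\mathbf F$. Suppose that the current cover has partners $vu$ and $v'u'$ in different components, where at least one of these components is a cycle and they are not both short cycles. Replace the two edges by $vu'$ and $v'u$. This merges the two components. Repeat for as long as possible, and call the result $F^*$. It has the following properties.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item $F^*$ has the same ends and starts as $\mathbf F$.
\item The vertex set of each cycle of $F^*$ is a union of vertex sets of cycles of $\mathbf F$. The short cycles of $F^*$ are cycles of $\mathbf F$.
\item If $e$ lies on a cycle $K$ of $F^*$ and $f\in F^*\cap\Phi(e)$, then $f$ lies on $K$, or both $e$ and $f$ lie on short cycles.
\end{enumerate}
Parts~(i) and~(ii) of Lemma~\ref{lem:key} follow from (F1), (F2) and Lemma~\ref{lem:measure}. It remains to prove~(iii).

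On the event of Lemma~\ref{lem:cycles}, we have $|\mathbf F\setminus F^*|\le2\kappa\log^2d$. The set $\mathbf F\setminus F^*$ and the cover $F^*$ determine $\mathbf F$, and any two edge weights differ by a factor of at most $16$. Also,
\begin{equation}\label{eq:price}
\sum_{J\subseteq E(G)}d^{-2|J|}\le(1+d^{-2})^{nd}\le\ee^{\kappa}.
\end{equation}
So, by Lemma~\ref{lem:measure}(iii), the probability that this event holds and $F^*=F$ is at most $x^F\exp(n+O(\kappa\log^3d))$. By Markov's inequality,
\begin{equation}\label{eq:typical}
\text{if $\psi\ge0$ satisfies~\eqref{eq:admissible}, then }\ \PP\bigl(\psi(F^*)>\ee^{\Lambda}\bigr)\le2d^{-3}.
\end{equation}

For $J\subseteq E(G)$, put
\[
\psi_J(F)=(1-\zeta/2)^{|F\cap\Phi(J)|}\exp\bigl(\zeta x(\Phi(J))/2\bigr).
\]
Apply Lemma~\ref{lem:huber}(i) with the weights on $\Phi(J)$ multiplied by $1-\zeta/2$. Together with~\eqref{eq:price}, it shows that $\sum_Jd^{-2|J|}\psi_J$ satisfies~\eqref{eq:admissible}. By~\eqref{eq:typical}, we may therefore assume that
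\begin{equation}\label{eq:T}
x(\Phi(J))\le(1+\zeta/2)\,|F^*\cap\Phi(J)|+O(\Lambda+|J|\log d)\qquad\text{for all }J\subseteq E(G).
\end{equation}

\step{Step 2: Short cycles.}
We show that $F^*$ has $o(\kappa)$ short cycles of length at least $3$, in expectation. Call an edge $e$ \emph{light} if $x(\Phi(e))<d^{0.9}$, and \emph{heavy} otherwise.

Suppose that such a cycle has a light edge. Then it consists of a path together with a walk of length three whose middle edge is light. A cover contains at most $n\ell_0$ paths with at most $\ell_0$ vertices. Apply Lemma~\ref{lem:walks} to the light edges with $\rho=4d^{-0.1}$, and apply Lemma~\ref{lem:measure}(ii) three times. The expected number of these cycles in $\mathbf F$ is then
\[
O\bigl(n\ell_0\cdot d^{2-0.025}\cdot(\ell_0^2/d)^3\bigr)=o(\kappa).
\]

For an edge $f$, let $m_f$ be the number of short cycles of $\mathbf F$ that have length at least $3$ and contain a partner of $f$. Such a cycle consists of a path that ends with a partner of $f$, together with one closing edge. A cover contains at most $d\ell_0$ such paths. So Lemma~\ref{lem:measure}(ii) gives $\EE m_f=O(\ell_0^3)$. Including a second cycle in the set $Q$ gives $\EE[m_f(m_f-1)]=O(\ell_0^3)\,\EE m_f$ in the same way. Hence $\EE m_f^2=O(\ell_0^6)$.

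Let $J$ contain one heavy edge from each short cycle of $F^*$ that has length at least $3$ and has a heavy edge. Let $Z$ be the number of vertices on short cycles of $\mathbf F$. By Corollary~\ref{cor:thin}, $\EE Z=O(\ell_0^3\kappa)$. By (F2) and (F3), both $|J|$ and $|F^*\cap\Phi(J)|$ are at most $Z$. So~\eqref{eq:T} gives $x(\Phi(J))=O(\Lambda+Z\log d)$. Now
\[
d^{0.9}|J|\le\sum_{f\in\Phi(J)}x_fm_f\le\Bigl(x(\Phi(J))\sum_fx_fm_f^2\Bigr)^{1/2}.
\]
By the Cauchy--Schwarz inequality, the right-hand side has expectation $O((\ell_0^4\kappa\cdot\ell_0^6n)^{1/2})=O(\kappa d^{0.505})$. Thus $\EE|J|=o(\kappa)$, as required.

\step{Step 3: Long cycles and thinly spread cycles.}
At most $\eps\kappa$ cycles are longer than $d/\eps$. Next consider the cycles $K$ of $F^*$ with $\ell\le|K|\le2\ell$ and $t(K)\le|K|^{0.3}$. By (F2) and Corollary~\ref{cor:thin}, their expected number is $O(\ell^{0.9}\kappa/\ell)$. Summing over $\ell=\ell_0,2\ell_0,4\ell_0,\dots$ gives $o(\kappa)$.

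Call a cycle $K$ of $F^*$ \emph{concentrated} if $\ell_0<|K|\le d/\eps$ and $t(K)>|K|^{0.3}$. It remains to show that, in expectation, only $o(\kappa)$ concentrated cycles contain no closed set.

\step{Step 4: The structure of concentrated cycles.}
We summarise each concentrated cycle by a few of its edges, in the spirit of Kleitman and Winston~\cite{KW}. Put $\sigma=d^{0.02}$.

First we set aside a region that $F^*$ uses too rarely. Among all $J\subseteq E(G)$ with
\[
x(\Phi(J))\ge\sigma|J|\qquad\text{and}\qquad|F^*\cap\Phi(J)|\le(1-\zeta)x(\Phi(J)),
\]
choose $J_0$ with $x(\Phi(J_0))$ as large as possible. Put $\Phi_0=\Phi(J_0)$. By~\eqref{eq:T}, each of $x(\Phi_0)$, $|F^*\cap\Phi_0|$ and $|J_0|\log d$ is $O(\Lambda)$.

Let $V_{\rm e}$ and $V_{\rm s}$ be the sets of ends and starts of $F^*$. Call a cycle $K$ \emph{clean} if
\[
|E(K)\cap\Phi_0|+\sum_{u\in V(K)}\bigl(a_u+b_u+x(V_{\rm e},u)+x(u,V_{\rm s})\bigr)\le\log^5d .
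\]
The sum of the left-hand side over all cycles has expectation $O(\Lambda)$. So the expected number of cycles that are not clean is $o(\kappa)$.

Let $K$ be a clean concentrated cycle. List its vertices \emph{backwards} as $v_0,v_1,\dots$, so that its edges are $e_i=v_iv_{i-1}$, with indices modulo $|K|$. Choose a vertex $z$ and a set $N\in\{N^+(z),N^-(z)\}$ with $|N\cap V(K)|=t(K)$.

We grow a set $J\subseteq E(K)$, starting from $J=\emptyset$, and we always write $\Phi=\Phi(J)\setminus\Phi_0$. Call an edge $e_{i'}$ \emph{near} if $|i-i'|\le6$ for some $i$ with $v_i\in N$ or $e_i\in\Phi$. While some near edge $e$ has $x(\Phi(e)\setminus(\Phi_0\cup\Phi))\ge\sigma$, add $e$ to $J$. When this stops, put
\begin{equation}\label{eq:Y}
Y=\bigl\{e\in E(G)\setminus(\Phi_0\cup\Phi):\ x\bigl(\Phi(e)\setminus(\Phi_0\cup\Phi)\bigr)<\sigma\bigr\}.
\end{equation}
Every near edge lies in $\Phi_0\cup\Phi\cup Y$. Lemma~\ref{lem:walks} applies to $Y$ with $\rho=4d^{-0.98}$.

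By (F3), all edges of $F^*\cap\Phi$ lie on $K$. Let $w$ be their number, and put $s_K=t(K)+w\ge d^{0.0003}$. We have $x(\Phi)\ge\sigma|J|$. So the maximality of $J_0$, applied to $J_0\cup J$, shows that
\begin{equation}\label{eq:w}
\sigma|J|\le x(\Phi)\le(1+2\zeta)w .
\end{equation}
Call an index $i$ a \emph{return} if one of the following holds.
\begin{enumerate}[label={\rm(R\arabic*)}]
\item $v_i\in N$ and $e_{i-5},\dots,e_i\in Y$.
\item $e_i\in\Phi$, and at least one of $e_{i-2}$ and $e_{i-3}$ lies in $Y$.
\end{enumerate}
Say that $K$ has \emph{type a} if it has at least $\zeta s_K$ returns.

Suppose that $K$ does not have type a. If $v_i\in N$ and $i$ is not a return, then one of $e_{i-5},\dots,e_i$ lies in $\Phi\cup\Phi_0$. Hence $t(K)\le6w+6\log^5d+\zeta s_K$, which gives $s_K\le8w$.

Let $I=\{i:e_i\in\Phi\}$. By (R2), both $I\setminus(I+2)$ and $I\setminus(I+3)$ have size at most $\zeta s_K+\log^5d\le9\zeta w$. All translates of $I$ have the same size, so it follows that
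\begin{equation}\label{eq:runs}
|I\setminus(I+1)|=|(I+1)\setminus I|\le18\zeta w .
\end{equation}
Let $S$ be the set of tails and $S'$ the set of heads of the edges $e_i$ with $i\in I$. Then $|S|=|S'|=w$ and $|S'\setminus S|\le18\zeta w$. Say that $K$ has \emph{type b} if the edges of $\Phi$ with head in $S$ have total weight at most $(1-\sqrt\zeta)w$. Say that it has \emph{type c} if the edges of $\Phi$ with tail in $S'$ have total weight at most $(1-\sqrt\zeta)w$.

If $K$ has none of the three types, then~\eqref{eq:w} gives $x(S,S)\ge(1-3\sqrt\zeta)|S|$. As $|S|\le d/\eps$ and $\zeta\ll\eps$, this implies $x(S,S)\ge|S|-\eps d$. It also implies $|S|\ge d/8$, because $x(S,S)\le4|S|^2/d$. So $S$ is closed. The following claim therefore completes the proof.

\begin{claim}\label{clm:types}
With probability $1-O(d^{-3})$, only $o(\kappa)$ clean concentrated cycles have type a, b or c.
\end{claim}

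\step{Step 5: Proof of Claim~\ref{clm:types}.}
We treat types a and b. Type c follows from the argument for type b after reversing all edges. We first define a family of functions $\psi$ that does not depend on $F^*$. We then show that one of them is large if $F^*$ has many cycles of type a or b.

A \emph{record} consists of the following data:
\begin{itemize}
\item a first vertex $v$, a length $m\le\zeta d$, a type (a or b) and an offset in $\{0,\dots,5\}$;
\item a vertex $z$, a set $N\in\{N^+(z),N^-(z)\}$ and a set $J\subseteq E(G)$.
\end{itemize}
We require that $v$, $z$ and the tails of the edges in $J$ form a connected set in the tenth power of the underlying graph of $G$. In a graph of maximum degree $\Delta$, a given vertex lies in at most $(\ee\Delta)^i$ connected sets of size $i$. So there are at most $d^{c(|J|+1)}$ records with given $v$ and $|J|$, where $c$ is an absolute constant. The \emph{price} of a record is $d^{-(c+2)(|J|+1)}$. The prices of all records sum to at most $n/d$.

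A \emph{plan} $P$ consists of a set $J_0\subseteq E(G)$ and a set of records. Its price is $d^{-2|J_0|}$ times the product of the prices of its records. By~\eqref{eq:price}, the prices of all plans sum to at most $\ee^{2\kappa}$.

A plan gives a naming rule for the process of Lemma~\ref{lem:huber}(ii). Take its records in a fixed order. For each record, name its first vertex, then the tail of the edge just added, and so on for $m$ steps. Abandon the record if the next vertex is a start or has already been named. After the last record, name the other vertices in a fixed order.

Each record defines sets $\Phi_0=\Phi(J_0)$, $\Phi=\Phi(J)\setminus\Phi_0$ and $Y$, the last by~\eqref{eq:Y}. Let $\psi_P$ be the product of the following factors.

\emph{Records of type a.} Skip as many steps as the offset, and divide the rest into blocks of six steps. A block is \emph{won} if its edges $e_{i-5},\dots,e_i$ satisfy (R1) or (R2) and all their tails were fresh. An edge with a fresh tail is added with probability $O(1/d)$, and $|\Phi|\le4dx(\Phi)$. So, by Lemma~\ref{lem:walks}, a block is won with conditional probability at most
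\[
p=O\bigl(d^{-0.735}+x(\Phi)\,d^{-1.245}\bigr).
\]
We take a factor $1/(1+p)$ when a block begins, and a factor $2$ if it is won.

\emph{Records of type b.} Consider a step of the record that follows the addition of an edge of $\Phi$ in the same record. Let $u$ be the named vertex. Let $g$ be the total weight of the edges outside $\Phi$ from available vertices to $u$. We take a factor $\ee^{g/4}$, and a further factor $1/2$ if the added edge is not in $\Phi$. Let $\alpha'$ be the sum of the $\alpha_v$ over the edges $vu$ in $\Phi$, and let $\alpha''\ge g/2$ be the sum over the other edges. The conditional expectation of the factor for this step is
\[
\ee^{g/4}\cdot\ee\,(\alpha'+\alpha''/2)\,\ee^{-\alpha'-\alpha''}\le\ee^{g/4-\alpha''/2}\le1 .
\]

It follows that $\psi_P$ has expectation at most $1$. By Lemma~\ref{lem:huber}(ii), the function $\sum_P\operatorname{price}(P)\psi_P$ satisfies~\eqref{eq:admissible}. By~\eqref{eq:typical}, we may assume that
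\begin{equation}\label{eq:plans}
\log\psi_P(F^*)+\log\operatorname{price}(P)\le\Lambda\qquad\text{for every plan }P .
\end{equation}

Now fix $F^*$. Let $\mathcal K$ be its set of clean concentrated cycles of type a or b. We construct a random plan, using the set $J_0$ from Step~4.

Going backwards around each $K\in\mathcal K$, cover its near edges greedily by edge-disjoint subpaths. Each subpath has at most $\zeta d$ edges and begins, in this backward order, with a near edge. This needs $O(1)$ subpaths for each cycle. Select each subpath independently with probability $\zeta$, and give it a uniformly random offset.

Together with the type of $K$ and the data $z$, $N$, $J$ of $K$, a selected subpath defines a record. The connectivity requirement holds by the way in which $J$ was grown. These records form the plan $P$. When the process outputs $F^*$, no record is abandoned.

Condition on a given subpath being selected, and fix a vertex. The expected weight of its edges to the heads of all selected edges is at most $4\zeta+\zeta=5\zeta$. The same bound holds for the weight of its edges from the tails of all selected edges.

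Suppose that $K$ has type a. For all but $O(1)$ of its returns $i$, the edges $e_{i-5},\dots,e_i$ lie in a single subpath. With probability $\zeta/6$, this subpath is selected and these edges form a block. By Markov's inequality, all six tails are then fresh with probability at least $1-60\zeta\ge1/2$. By~\eqref{eq:w} and the definition of a concentrated cycle,
\[
|K|\,p=O\bigl(|K|^{0.3}d^{-0.035}+wd^{-0.245}\bigr)=o(s_K).
\]
So the expected contribution of $K$ to $\log\psi_P(F^*)$ is at least
\[
\frac{\zeta\log2}{12}\bigl(\zeta s_K-O(1)\bigr)-o(s_K)\ge\frac{\zeta^2s_K}{20}.
\]

Suppose that $K$ has type b. All but $O(1)$ of the vertices $u\in S$ give rise to a factor when the relevant subpath is selected. Conditional on this selection, the expected value of $g$ at $u$ is at least
\[
1-x(\{e\in\Phi:e\text{ has head }u\})-b_u-x(V_{\rm e},u)-5\zeta .
\]
By~\eqref{eq:runs}, there are at most $18\zeta w$ factors $1/2$. Since $K$ is clean and $s_K\le8w$, its expected contribution is at least
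\[
\zeta\Bigl(\frac{\sqrt\zeta\,w-5\zeta w-\log^5d}{4}-18\zeta w-O(1)\Bigr)\ge\frac{\zeta^2s_K}{20}.
\]

Finally, by~\eqref{eq:w}, the records of $K$ lower $\log\operatorname{price}(P)$ by $O((|J|+1)\log d)=o(s_K)$. The set $J_0$ lowers it by $O(\Lambda)$. Taking expectations in~\eqref{eq:plans} therefore gives $\sum_{K\in\mathcal K}s_K=O(\Lambda)$. As $s_K\ge d^{0.0003}$, we conclude that $|\mathcal K|=o(\kappa)$. This proves Claim~\ref{clm:types}.

Steps 2--5 show that the expectation in Lemma~\ref{lem:key}(iii) is at most $\eps\kappa+o(\kappa)$, as required. \qed

\section{Conclusion}

\subsection{Small degrees}
Conjecture~\ref{conj:LPY} is not settled here for $d<d_0$. We have not tried to optimise $d_0$. Our argument needs small powers of $d$ to exceed powers of $\log d$, so a different idea seems necessary to reach every degree.

\subsection{Cycle covers}
The example in Section~\ref{sec:example} shows that the bound of $n/(d+1)$ cycles from~\cite{LPY} can fail when $d$ is about $\sqrt{n/2}$. Does it hold whenever $d\ge C\sqrt n$, for some constant $C$? Our proof uses the freedom of paths in two places. The root in Section~\ref{sec:random} lets the random walk escape, and in Section~\ref{sec:proofmain} the two endpoints of a path absorb clusters. The example shows that the second use cannot simply be dropped.

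\end{document}
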